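\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{qux}[thmx]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark*}{Remark}
\newtheorem*{outl}{Outline}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
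\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}

\title{Superrigidity of geometric quasihomomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A geometric quasihomomorphism is a map $f$ with $f(xy)\in f(x)Kf(y)K$ for a fixed compact set $K$. Unlike Ulam's notion, this one survives bounded perturbations. We prove that Margulis superrigidity holds for these maps: on a lattice in a semisimple real algebraic group with all factors of rank at least two, every geometric quasihomomorphism to a real algebraic group is at bounded distance from a homomorphism. This fails as soon as one factor has rank one. For discrete targets and arbitrary sources, we show that the geometric and algebraic quasihomomorphisms of Fujiwara and Kapovich are bounded perturbations of Ulam quasihomomorphisms. This solves a problem recorded by Hartnick and Schweitzer.
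\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group and $G$ a locally compact group. A subset of $G$ is \emph{bounded} if its closure is compact. Following Fujiwara--Kapovich \cite{FK}, a map $f\colon\Gamma\to G$ is an \emph{Ulam}, a \emph{geometric}, or an \emph{algebraic quasihomomorphism} if there is a bounded set $K\subset G$ such that, respectively,
\[f(xy)\in f(x)f(y)K,\qquad f(xy)\in f(x)Kf(y)K,\qquad f(xy)\in Kf(x)Kf(y)K\]
for all $x,y\in\Gamma$. Two maps $f,g\colon \Gamma\to G$ are \emph{close} if $f(x)\in g(x)K$ for some bounded $K$ and all $x$, and \emph{weakly close} if $f(x)\in Kg(x)K$. Geometric quasihomomorphisms are stable under closeness, and algebraic ones under weak closeness.

Our main result classifies the geometric quasihomomorphisms from higher-rank lattices to real (linear) algebraic groups. By a \emph{higher-rank group} we mean the group of real points of a connected, simply connected, semisimple algebraic $\RR$-group \emph{all} of whose simple factors have real rank at least two.\footnote{Simple connectedness is a normalisation: one can pull a lattice back to the simply connected algebraic cover, and then pass to a torsion-free subgroup of finite index.}

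\begin{thmx}[Main theorem]\label{main}
Let $\Gamma$ be a lattice in a higher-rank group $L$, and let $G$ be a real algebraic group. Every geometric quasihomomorphism $f\colon\Gamma\to G$ is close to the restriction of a unique continuous homomorphism $\rho\colon L\to G$.
\end{thmx}

Ulam quasihomomorphisms are well understood for two classes of targets. Fujiwara--Kapovich \cite{FK} showed that for discrete $G$ they are built from homomorphisms and sections of bounded central extensions. Douba, Fournier-Facio, Hughes and Machado \cite{DFHM} proved the analogue for real algebraic $G$, and their paper is our starting point. Both proofs rest on the fact that the conjugates of the defect by the image of $f$ stay bounded. This is a fragile algebraic constraint: changing a single value of a homomorphism to $\mathrm{PSL}_2(\RR)$ can destroy Ulam's condition \cite[Section 3.1]{DFHM}. It is therefore natural to ask how much rigidity remains for the notions that tolerate perturbation, where this constraint is absent.

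For semisimple $G$, the geometric condition is a statement about distances. Recall that the symmetric space of $G$ carries a distance $\vec d$ with values in a closed Weyl chamber, given by the Cartan decomposition. It is the complete invariant of a pair of points under $G$.

\begin{corx}\label{symmetric}
Let $\Gamma$ be a lattice in a higher-rank group $L$, and let $u$ be a map from $\Gamma$ to the symmetric space of a Zariski-connected semisimple real algebraic group $G$. Suppose that
\[\sup_{\gamma,x,y\in\Gamma}\big\|\vec d(u(\gamma x),u(\gamma y))-\vec d(u(x),u(y))\big\|<\infty.\]
Then $u$ is at bounded distance from an orbit map of a continuous homomorphism $L\to G$.
\end{corx}

When $f$ is a homomorphism, Theorem~\ref{main} is a form of Margulis superrigidity \cite{Margulis}. When $G=\RR$, it is the Burger--Monod theorem on quasimorphisms \cite{BM}. When $f$ is an Ulam quasihomomorphism, it sharpens the application of \cite{DFHM} to lattices, since it needs no finite-index subgroup, no compact kernel and no non-Hermitian hypothesis. Among related results, Haettel's theorem \cite{Haettel} concerns hyperbolic targets. The rigidity theorems for quasi-isometries and quasi-isometric embeddings \cite{KL,Eskin,FW} allow multiplicative errors, but require source and target of equal rank. Here the rank of $G$ is arbitrary, and $f$ is not assumed to be proper. Finally, $f(x)^{-1}f(xy)$ defines a cocycle over a compact $\Gamma$-space. Zimmer's cocycle superrigidity \cite{Zimmer} does not apply to it, because this space need not carry an invariant measure.

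Most of the proof tolerates unbounded errors. Write $\kappa(g)\in\RR^n$ for the decreasing list of logarithms of the singular values of $g\in\GL_n(\RR)$, and $|\cdot|$ for a word length on $\Gamma$. Geometric quasihomomorphisms are the case of bounded $\omega$ in the next statement.

\begin{thmx}[Main theorem, sublinear form]\label{sublinear}
Let $\Gamma$ be a lattice in a higher-rank group $L$. Let $f\colon\Gamma\to\GL_n(\RR)$ satisfy
\begin{equation}\label{hyp}
\|\kappa(f(\delta)^{-1}f(\delta\gamma))-\kappa(f(\gamma))\|\le\omega(|\gamma|)\qquad\text{for all }\gamma,\delta\in\Gamma,
\end{equation}
where $\omega\colon[0,\infty)\to[0,\infty)$ is non-decreasing and $\omega(t)=o(t)$. Then $f$ is close to a map $\gamma\mapsto\rho(\gamma)\psi(\gamma)$, where $\rho\colon L\to\GL_n(\RR)$ is a continuous representation, and $\psi$ takes values in the centraliser of $\rho(L)$ and has zero drift.
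\end{thmx}

Zero drift means sublinear growth on average (Definition~\ref{drift}). The map $\gamma\mapsto\exp\sqrt{|\gamma|}\in\GL_1(\RR)$ shows that the factor $\psi$ is needed.

\medskip

The hypotheses of Theorem~\ref{main} are sharp in two ways. It is false for algebraic quasihomomorphisms (Example~\ref{ex length}), and it is false whenever there is a factor of rank one.

\begin{thmx}\label{rankone}
Let $\Gamma$ be a non-elementary hyperbolic group, or a lattice in a connected linear semisimple Lie group without compact factors and with a factor of real rank one. Then for some $m$ there is a geometric quasihomomorphism $\Gamma\to\SO(m,1)$ that is not close to an Ulam quasihomomorphism on any finite-index subgroup.
\end{thmx}

This is a short deduction from the embedding theorem of Bonk--Schramm \cite{BS}. It applies to $\SL_2(\ZZ[\sqrt2])$, for which the theorems of Margulis and Burger--Monod both hold. So Theorem~\ref{main} is not a formal consequence of those two results.

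\medskip

For discrete targets the situation is different: rigidity holds for every source.

\begin{thmx}\label{discrete}
Let $\Gamma$ be any group and let $G$ be a discrete group.
\begin{enumerate}
\item Every geometric quasihomomorphism $\Gamma\to G$ is close to an Ulam quasihomomorphism.
\item Every algebraic quasihomomorphism $\Gamma\to G$ is weakly close to an Ulam quasihomomorphism.
\end{enumerate}
\end{thmx}

The second statement is recorded as an open problem by Hartnick--Schweitzer \cite{HS}. The closest earlier result is due to Moravec \cite{Moravec}, who treated the smaller class of \emph{middle} quasihomomorphisms, defined by $f(xy)\in f(x)Kf(y)$. By Theorem~\ref{discrete}, the structure theory of \cite{FK} extends to all three notions. For instance, an algebraic quasihomomorphism from an irreducible higher-rank lattice to a hyperbolic group or to a mapping class group has finite image.

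\begin{remark*}
Two assertions in the literature conflict with Theorem~\ref{discrete}. In \cite{FK} (arXiv version) it is stated that Brooks' construction yields exotic middle quasihomomorphisms of free groups. This already conflicts with \cite{Moravec}, and Example~\ref{ex brooks} shows what goes wrong for maps of this kind. The exotic geometric quasihomomorphisms to nilpotent lattices in \cite{BV} rely on a theorem that was disproved in \cite{DFHM} and withdrawn in the erratum to \cite{BV}.
\end{remark*}

Our proof of the main theorem uses Lie algebras and complete reducibility, which leaves the following open.

\begin{qux}
Does Theorem~\ref{main} have an analogue over non-Archimedean local fields, in particular in positive characteristic?
\end{qux}

\begin{outl}
Section~\ref{s:gen} contains elementary observations. Section~\ref{s:discrete} proves Theorem~\ref{discrete} and is independent of what follows. In Section~\ref{s:lattices} we collect facts on lattices, and show that geometric quasihomomorphisms of zero drift are bounded. This uses Hrushovski's quasi-models and Ozawa's property (TTT), which contains the case $G=\RR$. Section~\ref{s:proof} proves Theorems~\ref{main} and~\ref{sublinear} and Corollary~\ref{symmetric}. There we construct $\rho$ by adapting an argument of Margulis, with H\"older regularity taking over the role of equivariance. Theorem~\ref{rankone} is proved in Section~\ref{s:cex}.
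\end{outl}

\section{Generalities on geometric quasihomomorphisms}\label{s:gen}

\begin{notn}
Throughout, $V$ is a Euclidean space of dimension $n$. For $g\in\GL(V)$, the entries $\kappa_1\ge\dots\ge\kappa_n$ of $\kappa(g)$ satisfy $\kappa_1+\dots+\kappa_i=\log\|\bigwedge^ig\|$. The Euclidean norm $\|\kappa(g^{-1}h)\|$ is the Riemannian distance between the images of $g$ and $h$ in $\GL(V)/\mathrm{O}(V)$. We will often use the standard inequality
\begin{equation}\label{lip}
\|\kappa(g_1gg_2)-\kappa(g)\|\le\|\kappa(g_1)\|+\|\kappa(g_2)\|.
\end{equation}
It also holds for the Cartan projection of a semisimple group. It shows that changing the inner product on $V$ changes $\kappa$ by a bounded amount.
\end{notn}

\begin{lemma}\label{cartan}
A map close to a geometric quasihomomorphism is a geometric quasihomomorphism. A map $f\colon\Gamma\to\GL(V)$ is a geometric quasihomomorphism if and only if
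\[\sup_{\gamma,\delta\in\Gamma}\|\kappa(f(\delta)^{-1}f(\delta\gamma))-\kappa(f(\gamma))\|<\infty.\]
The same holds for a Zariski-connected semisimple real algebraic target and its Cartan projection.
\end{lemma}

\begin{proof}
The definition reads $f(\delta)^{-1}f(\delta\gamma)\in Kf(\gamma)K$. Multiplying the values of $f$ on the right by bounded elements preserves this, after enlarging $K$. The inclusion implies the displayed bound by \eqref{lip}. The converse follows from the Cartan decomposition.
\end{proof}

\begin{defn}
A \emph{length function} on $\Gamma$ is a symmetric subadditive function $\Gamma\to[0,\infty)$ vanishing at $1$. For a map $f\colon\Gamma\to\GL(V)$, set
\[\ell_f(\gamma)\coloneqq\sup_{\delta\in\Gamma}\|\kappa(f(\delta)^{-1}f(\delta\gamma))\|.\]
\end{defn}

If $\ell_f$ is finite, as it is under \eqref{hyp}, then it is a length function. If $f$ is a geometric quasihomomorphism, then Lemma~\ref{cartan} gives a constant $C_f$ with
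\begin{equation}\label{rough}
\ell_f(\gamma^{-1}\gamma')\le\|\kappa(f(\gamma)^{-1}f(\gamma'))\|+C_f\qquad\text{for all }\gamma,\gamma'\in\Gamma.
\end{equation}

\section{The discrete case}\label{s:discrete}

In this section $G$ is discrete and $\hat G=G\cup\{\infty\}$ is its one-point compactification. Conjugation by an element of $G$ extends to a homeomorphism of $\hat G$ fixing $\infty$.

The group $\Gamma$ acts by right multiplication on the compact space $\beta\Gamma$ of ultrafilters on $\Gamma$. Fix a minimal non-empty closed invariant subset $I\subset\beta\Gamma$. If $w$ is a point of a compact Hausdorff right $\Gamma$-space, then $q\mapsto wq\coloneqq\lim_{z\to q}wz$ is continuous and equivariant, so $wI$ is a minimal set. Minimal subflows of this kind are also the tool used in \cite{KP} to study approximate subgroups.

\begin{proof}[Proof of Theorem~\ref{discrete}(1)]
Let $S\ni1$ be a finite symmetric set such that
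\[c(z,x)\coloneqq f(z)^{-1}f(zx)\in Sf(x)S\qquad\text{for all }z,x\in\Gamma.\]
For fixed $x$ this takes finitely many values, so $c$ extends to a continuous map $\beta\Gamma\times\Gamma\to G$. It satisfies $c(q,xy)=c(q,x)c(qx,y)$. Fix $q\in I$ and set $g(x)\coloneqq c(q,x)$. Let
\[U\coloneqq\{u\in G:\ \lim_{z\to q}g(z)^{-1}ug(z)\in S^4\}.\]
Since conjugation is injective, $|U|\le|S^4|$.

We claim that $B\coloneqq\{g(x)^{-1}ug(x):u\in U,\ x\in\Gamma\}$ is finite. Let $\Gamma$ act on $I\times\hat G$ by
\[(q',v)x=(q'x,\ c(q',x)^{-1}v\,c(q',x)).\]
Let $u\in U$, and consider the minimal set $Z=(q,u)I$. Its point $(q,u)q$ lies outside the closed invariant set $I\times\{\infty\}$. So $Z$ is disjoint from that set, and by compactness $Z\subset I\times B_u$ for a finite set $B_u\subset G$. As $Z$ is closed, its fibres satisfy $Z_{q''}\subset Z_{q'}$ for all $q''$ near $q'$. The set of points whose fibre has maximal cardinality is thus closed and invariant, so it is all of $I$. Hence the fibres are locally constant, and $Z$ is open. The orbit closure of $(q,u)$ meets the open invariant set $Z$, so the orbit is contained in $Z$. This says that $g(x)^{-1}ug(x)\in B_u$ for all $x$, and proves the claim.

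Now fix $\gamma,x\in\Gamma$. For every $z$, both $f(\gamma x)^{-1}f(\gamma z)$ and $g(x)^{-1}g(z)$ lie in $Sf(x^{-1}z)S$. Hence there are $s,s'\in S^2$ such that
\[f(\gamma x)^{-1}f(\gamma z)=s\,g(x)^{-1}g(z)\,s'\qquad\text{for $q$-almost all }z.\]
Set $h(\gamma,x)\coloneqq f(\gamma x)s\,g(x)^{-1}$, so that $f(\gamma z)\in h(\gamma,x)g(z)S^2$ for $q$-almost all $z$. Comparing with the case $x=1$ gives $h(\gamma,1)^{-1}h(\gamma,x)\in U$. Therefore
\[f(\gamma x)\in h(\gamma,1)\,U g(x)S^2\subset h(\gamma,1)\,g(x)BS^2.\]
Set $f'(\gamma)\coloneqq h(\gamma,1)h(1,1)^{-1}$. Comparing with the case $\gamma=1$, we find a finite set $K$ such that
\[f(\gamma x)\in f'(\gamma)f(x)K\qquad\text{for all }\gamma,x\in\Gamma.\]
Taking $x=1$ shows that $f'$ is close to $f$. We may then replace $f$ by $f'$ on both sides, enlarging $K$. So $f'$ is an Ulam quasihomomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discrete}(2)]
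By the first part, it suffices to find a geometric quasihomomorphism weakly close to $f$. For a finite symmetric set $S\ni1$, we can write
\[f(zx)=s(z,x)f(z)c(z,x),\qquad s(z,x)\in S,\quad c(z,x)\in Sf(x)S.\]
As before, $s$ and $c$ extend continuously to $\beta\Gamma\times\Gamma$. For $h\in G$, put
\[j_q(h)\coloneqq\lim_{z\to q}f(z)^{-1}hf(z)\in\hat G.\]
This is continuous in $q$, and
\begin{equation}\label{jq}
j_{qx}(h)=c(q,x)^{-1}\,j_q\big(s(q,x)^{-1}h\,s(q,x)\big)\,c(q,x).
\end{equation}

We claim that $D\coloneqq G\cap\bigcup_{q\in I}j_q(S^3)$ is finite. Choose $q_0\in I$ maximising the number of $h\in S^5$ with $j_{q_0}(h)\neq\infty$. Points of $G$ are isolated in $\hat G$, so these values persist near $q_0$, and by maximality no other element of $S^5$ acquires a value in $G$. Thus $j_q=j_{q_0}$ on $S^5$ for all $q$ in an open neighbourhood $O$ of $q_0$ in $I$. By minimality and compactness, $I=OE$ for a finite set $E\subset\Gamma$. The claim follows from \eqref{jq} applied to $q\in O$ and $x\in E$.

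Expanding $f(zxy)$ in two ways gives
\[\big(c(z,x)c(zx,y)\big)^{-1}c(z,xy)=f(zxy)^{-1}\,s(zx,y)s(z,x)s(z,xy)^{-1}\,f(zxy).\]
Fix $q\in I$ and let $z\to q$. The left side takes finitely many values, and the right side tends to an element of $j_{qxy}(S^3)$. So $c(q,xy)\in c(q,x)c(qx,y)D$. The map $g(x)\coloneqq c(q,x)\in Sf(x)S$ is weakly close to $f$, and satisfies $g(xy)\in g(x)S^2g(y)S^2D$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex brooks}
Let $F$ be free on $a,b,c$. Let $f\colon F\to F$ be the Brooks-type map that keeps, in order, the occurrences of $(ab)^{\pm1}$ and $c^{\pm1}$ in a reduced word and deletes the rest. If there is no cancellation in $xy$, then $f(xy)\in f(x)\{1,(ab)^{\pm1}\}f(y)$. But for $x=ac^{-m}$ and $y=c^mbc^m$ we have
\[f(x)^{-1}f(xy)=c^mabc^m,\qquad f(y)=c^{2m}.\]
No finite set $K$ satisfies $c^mabc^m\in Kc^{2m}K$ for all $m$. So $f$ is not geometric.
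\end{example}

\begin{example}\label{ex length}
Let $\Gamma$ be infinite and finitely generated, and let $f(x)\in\SL_2(\RR)$ be diagonal with entries $e^{\pm|x|/2}$. Any three lengths satisfying the triangle inequalities are realised by a triangle in $\HH^2$. So $f(xy)\in Kf(x)Kf(y)K$ with $K=\SO(2)$, and $f$ is an unbounded algebraic quasihomomorphism. Since a higher-rank group has no non-trivial continuous homomorphism to $\SL_2(\RR)$, Theorem~\ref{main} fails for algebraic quasihomomorphisms, even up to weak closeness.
\end{example}

\section{Higher-rank lattices}\label{s:lattices}

Let $\Gamma$ be a lattice in a higher-rank group $L$ with Lie algebra $\fl$; see \cite{Margulis,Morris} for background. The Lie group $L$ is connected, has property (T), and is the direct product of its simple factors. Every finite-dimensional representation of $\fl$ integrates to an algebraic representation of $L$. The lattice $\Gamma$ is finitely generated and Zariski-dense. Fix a Cartan decomposition $L=K_L\exp(\fa^+)K_L$, with Cartan projection $\kappa_L\colon L\to\fa^+\subset\fa$, and put $A=\exp\fa$.

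\begin{notn}
Let $d$ be a left-invariant Riemannian metric on $L$. Let $p\colon L\to\Gamma$ be a Borel nearest-point map with $p(\gamma x)=\gamma p(x)$ for $\gamma\in\Gamma$. Set
\[r(x)\coloneqq d(x,\Gamma),\qquad\alpha(x,g)\coloneqq p(x)^{-1}p(xg)\in\Gamma.\]
Both depend only on the class of $x$ in $\Gamma\backslash L$, which carries its invariant probability measure. From now on $t$ denotes an integer.
\end{notn}

By \cite{LMR}, we have $|\gamma|\le C\,d(1,\gamma)$ for some constant $C$, so every length function on $\Gamma$ satisfies such a bound. The measure of $\{r\ge s\}$ decays exponentially in $s$ \cite[Section 5]{KM}, so $r\in L^1(\Gamma\backslash L)$. Both facts are stated there for irreducible lattices, and they pass to products and to commensurable lattices. By the Borel--Cantelli lemma, for each $a\in L$ and almost every $x$,
\begin{equation}\label{cusp}
r(xa^t)=o(|t|)\qquad\text{as }t\to\pm\infty.
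\end{equation}

The next two lemmas are well known; the second is a variant of a result of \cite{AMS}.

\begin{lemma}\label{borel}
In a continuous finite-dimensional representation of $L$, every vector with bounded $\Gamma$-orbit is fixed by $L$.
\end{lemma}

\begin{proof}
These vectors form a $\Gamma$-invariant subspace with a $\Gamma$-invariant inner product. By Zariski-density, both are $L$-invariant. Having no compact factors, $L$ acts trivially on this subspace.
\end{proof}

\begin{lemma}\label{ams}
There are a finite set $E\subset\Gamma$ and a constant $C$ such that for all $g,h\in L$, some $\sigma\in E$ satisfies $\|\kappa_L(g\sigma h)-\kappa_L(g)-\kappa_L(h)\|\le C$.
\end{lemma}

\begin{proof}
Choose finitely many irreducible representations $\pi_j$ whose highest restricted weights $\varpi_j$ span $\fa^*$, with norms such that $\log\|\pi_j(g)\|=\varpi_j(\kappa_L(g))$. Let $P_j,Q_j$ be endomorphisms of norm one. By irreducibility, no function $\sigma\mapsto P_j\pi_j(\sigma)Q_j$ vanishes identically on $L$. By Zariski-density, they are all non-zero at some $\sigma\in\Gamma$. By compactness, $\sigma$ can be taken from a fixed finite set, with a uniform lower bound on the norms. Apply this to the normalisations of $\pi_j(g)$ and $\pi_j(h)$.
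\end{proof}

\begin{defn}\label{drift}
A length function $\ell$ on $\Gamma$ has \emph{zero drift} if
\[\bar\ell(g)\coloneqq\int_{\Gamma\backslash L}\ell(\alpha(x,g))\,dx=o(d(1,g))\qquad\text{as }g\to\infty\text{ in }L.\]
A map $\psi\colon\Gamma\to\GL(V)$ has zero drift if $\ell_\psi$ is finite and has zero drift.
\end{defn}

\begin{lemma}\label{spanning}
Let $\ell$ be a length function. Suppose that for every $X$ in a spanning subset of $\fa$, we have $\ell(\alpha(x,\exp tX))=o(t)$ almost everywhere as $t\to+\infty$. Then $\ell$ has zero drift. Conversely, zero drift implies this estimate for every $X\in\fa$.
\end{lemma}

\begin{proof}
The function $\bar\ell$ is symmetric and subadditive. It is bounded on compact sets because $r$ is integrable. By Kingman's subadditive ergodic theorem, $\ell(\alpha(x,\exp tX))/t$ converges almost everywhere and in $L^1$. So the limit vanishes if and only if $\bar\ell(\exp tX)=o(t)$. Finally, given a basis $(X_j)$ of $\fa$, every $g\in L$ equals $\prod_j\exp(t_jX_j)$ up to bounded factors on both sides, with integers $t_j=O(1+d(1,g))$.
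\end{proof}

\begin{prop}\label{zero drift}
A geometric quasihomomorphism $\psi\colon\Gamma\to\GL(V)$ of zero drift is bounded.
\end{prop}

We need two external results. A symmetric set $\Lambda\ni1$ in a group is an \emph{approximate subgroup} if $\Lambda^2$ is covered by finitely many left translates of $\Lambda$.

\begin{thm}[{\cite[Section 4]{Hru}; see also \cite{KP}}]\label{model}
Let $\Lambda$ be an approximate subgroup. There are a locally compact group $H$, a compact conjugation-invariant set $D\subset H$, and a map $\phi\colon\langle\Lambda\rangle\to H$ with $\phi(xy)\in\phi(x)\phi(y)D$, such that $\phi(\Lambda)$ is bounded and the preimage of each bounded set lies in a power of $\Lambda$.
\end{thm}

The closed normal subgroup $N$ generated by $D$ is compactly generated and amenable. Indeed, the elements of $N$ with bounded conjugacy class form a dense subgroup, which is closed because $N$ is compactly generated \cite[Theorem 1.5]{Losert}. A compactly generated group with bounded conjugacy classes is compact-by-abelian \cite[Theorem 3.20]{GM}. See also \cite[Proposition C.3]{Hru}.

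\begin{thm}[\cite{Ozawa,Dumas}]\label{ttt}
Every Ulam quasihomomorphism from $\Gamma$ to a compactly generated amenable locally compact group is bounded.
\end{thm}

Indeed, by \cite{Dumas} the simple factors of $L$ have property (TTT). It passes to finite products directly from the definition, and to lattices by \cite{Dumas}. The statement is then \cite[Theorem A]{Ozawa}.

\begin{proof}[Proof of Proposition~\ref{zero drift}]
Let $\ell=\ell_\psi$ and $B_s=\{\gamma:\ell(\gamma)\le s\}$. The image of $\psi(B_s)$ in $\GL(V)/\mathrm{O}(V)$ lies in a ball of radius $s$. This ball is covered by at most $e^{c(s+1)}$ unit balls, where $c$ depends only on $n$. Choose $s_0\ge C_\psi+2$ so large that $\Lambda\coloneqq B_{s_0}$ generates $\Gamma$. By \eqref{rough}, the set $B_s$ is covered by at most $e^{c(s+1)}$ left translates of $\Lambda$. In particular, $\Lambda$ is an approximate subgroup. Take $\phi$, $H$ and $N$ as above. Then $\phi$ induces a homomorphism $\theta\colon\Gamma\to Q\coloneqq H/N$.

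We claim that $\theta(\Gamma)$ is bounded. The argument follows Guivarc'h's proof that non-amenability forces positive drift \cite{Guivarch}. Suppose that $\theta(\Gamma)$ is unbounded. Then $L^2(Q)$, with the left regular action, has no non-zero $\Gamma$-invariant vector. Let $\pi$ be the induced representation: $L$ acts by right translation on the $\Gamma$-equivariant maps $L\to L^2(Q)$ that are square-integrable over $\Gamma\backslash L$. It has no non-zero invariant vector. By property (T), there is a compactly supported probability measure $\nu$ on $L$ with $\|\pi(\nu)\|<1$ \cite[Appendix G.4]{BHV}.

For a bounded open set $W\subset Q$, let $\xi_W(x)$ be the indicator function of $\theta(p(x))W$. Then $\|\xi_W\|^2=\vol(W)$, for left Haar measure. Fix a bounded open identity neighbourhood $O$, and put $O_s=\theta(B_s)O$. Since $\theta(\Lambda)$ is bounded, $\vol(O_s)\le C e^{cs}$. If $\alpha(x,g)\in B_s$, then $\theta(p(xg))O\subset\theta(p(x))O_s$. So Markov's inequality gives
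\[\langle\pi(g)\xi_O,\xi_{O_s}\rangle\ge\vol(O)\big(1-\bar\ell(g)/s\big).\]
By zero drift, there are positive numbers $s_t=o(t)$ with $\bar\ell\le s_t/2$ on the support of $\nu^{*t}$. Integrating against $\nu^{*t}$, we get
\[\tfrac12\vol(O)\le\|\pi(\nu)\|^t\big(\vol(O)\,Ce^{cs_t}\big)^{1/2}.\]
The right side tends to $0$, a contradiction.

So $\overline{\theta(\Gamma)}$ is a compact group. Its preimage in $H$ is compactly generated and amenable, and contains $\phi(\Gamma)$. By Theorem~\ref{ttt}, $\phi$ is bounded, so $\Gamma$ is a power of $\Lambda$. Hence $\ell$ is bounded, and so is $\psi$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We keep the notation of Section~\ref{s:lattices}, and fix a map $f\colon\Gamma\to\GL(V)$ satisfying \eqref{hyp}. Boundedness of $\omega$ is not needed until Claim~\ref{separate}.

\subsection{Setup}

Extend $f$ to $L$ by $f(x)\coloneqq f(p(x))$. Each $x\in L$ defines a Euclidean norm $\|v\|_x\coloneqq\|f(x)^{-1}v\|$ on $V$. We use the same symbol for the induced norms on exterior powers, and for the operator norm on $\End(V)$ and its complexification. The vector
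\[\kappa(x,y)\coloneqq\kappa(f(y)^{-1}f(x))\]
lists the logarithmic singular values of the identity map $(V,\|\cdot\|_x)\to(V,\|\cdot\|_y)$. Put $\Delta(x,y)=r(x)+d(x,y)+r(y)$, which bounds $d(p(x),p(y))$. Since $\ell_f$ is a length function and \eqref{hyp} holds, there is a constant $C$ such that
\begin{equation}\label{basic}
\|\kappa(x,y)\|\le C\Delta(x,y),\qquad\|\kappa(\gamma x,\gamma y)-\kappa(x,y)\|\le2\omega(C\Delta(x,y))
\end{equation}
for all $x,y\in L$ and $\gamma\in\Gamma$.

If $f$ were a homomorphism, one would now study $\Gamma$-equivariant maps $L\to\End(V)$. We have no action of $\Gamma$ on $V$, so we ask instead that the \emph{estimates} be invariant.

\begin{defn}
A \emph{gauge} is a $\Gamma$-invariant measurable function $M\colon L\to[1,\infty]$ that is finite almost everywhere. A measurable map $s\colon L\to\End(V)$ is \emph{tame} if there are a gauge $M$ and $\beta>0$ such that
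\[\|s(x)\|_x\le M(x),\qquad\|s(x)-s(y)\|_x\le M(x)M(y)\,d(x,y)^\beta\]
whenever $d(x,y)\le1$.
\end{defn}

A gauge may be set to $\infty$ on any invariant null set, so tameness is unaffected by changes on null sets. Let $\cT$ be the space of tame maps, up to equality almost everywhere. We write $P\lesssim Q$ if $P\le M(x)M(y)Q$ for a gauge $M$ independent of all the variables involved; when there is no $y$, we take $y=x$.

\begin{lemma}\label{algebra}
The space $\cT$ is a unital algebra, on which $L$ acts by the automorphisms $(R_gs)(x)=s(xg)$.
\end{lemma}

\begin{proof}
Products and right translates of gauges are gauges. By \eqref{basic}, the norms at $x$ and $y$ are comparable in the sense of $\lesssim$ whenever $d(x,y)$ is at most a fixed constant. This gives stability under sums and products, and lets us replace $\|\cdot\|_{xg}$ by $\|\cdot\|_x$ for fixed $g$. Right translation by $g$ is $C_g$-Lipschitz for some $C_g\ge1$, which gives the H\"older estimate for $R_gs$ when $d(x,y)\le1/C_g$. For the remaining pairs it follows from the bound on the norm.
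\end{proof}

\subsection{The Oseledets splitting}

Call $X\in\fa$ \emph{full} if its component in every simple factor of $\fl$ is non-zero. Fix a full $X$, and put $a=\exp X$. The contracting and expanding horospherical subgroups of $a$ generate $L$. So $a$ acts ergodically on $\Gamma\backslash L$, by Mautner's lemma.

\begin{prop}\label{oseledets}
There is $\Phi_X\in\cT$ such that, for almost every $x$, the operator $\Phi_X(x)$ is diagonalisable over $\RR$ and
\begin{equation}\label{track}
\big\|\kappa\big(f(xa^t)^{-1}e^{t\Phi_X(x)}\big)\big\|=o(|t|)\qquad\text{as }t\to\pm\infty.
\end{equation}
If $g\in L$ satisfies $\Ad(g)X=\pm X$, then $R_g\Phi_X=\pm\Phi_X$.
\end{prop}

H\"older continuity of Oseledets subspaces on large sets goes back to Brin \cite{Brin}. We give the proof, because we do not have a cocycle over $\Gamma\backslash L$, and we need all bounds to be uniform along $\Gamma$-orbits.

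\begin{claim}\label{exponents}
There are $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ and an infinite set $\Sigma\subset\NN$ such that, uniformly on almost every $\Gamma$-orbit in $L$,
\[\tfrac1t\kappa(x,xa^t)\to\lambda,\qquad\tfrac1t\kappa(xa^{-t},x)\to\lambda\qquad\text{as }t\to+\infty,\]
and $\frac1{2t}\kappa(xa^{-t},xa^t)\to\lambda$ as $t\to+\infty$ in $\Sigma$.
\end{claim}

\begin{proof}
Let $k_i(x,y)=\sup_{\gamma\in\Gamma}(\kappa_1+\dots+\kappa_i)(\gamma x,\gamma y)$. This is $\Gamma$-invariant, satisfies the triangle inequality, and is $O(\Delta(x,y))$. By Kingman's theorem and ergodicity, $k_i(x,xa^t)/t$ and $k_i(xa^{-t},x)/t$ converge to constants, almost everywhere and in $L^1(\Gamma\backslash L)$. The constants agree because the integrals do. By invariance of the measure, $k_i(xa^{-t},xa^t)/2t$ has the same limit in $L^1$, hence almost everywhere along a subsequence. Finally, by \eqref{basic} and \eqref{cusp}, each term in the supremum differs from $k_i$ by $o(t)$ at these pairs, uniformly in $\gamma$.
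\end{proof}

Fix an index $i$ with $2\tau\coloneqq\lambda_i-\lambda_{i+1}>0$. For $t\ge0$, let $S_t^+(x)$ be spanned by the last $n-i$ singular directions of the identity $(V,\|\cdot\|_x)\to(V,\|\cdot\|_{xa^t})$. Let $S_t^-(x)$ be spanned by the last $i$ singular directions of the identity $(V,\|\cdot\|_x)\to(V,\|\cdot\|_{xa^{-t}})$. Only countably many norms occur, so these choices can be made measurably. On each Grassmannian we use the metric
\[\angle_x(S,S')=\max\{\dist_x(v,S'):v\in S,\ \|v\|_x=1\}.\]

\begin{claim}\label{holder}
For almost every $x$, the spaces $S_t^\pm(x)$ converge to spaces $S^\pm(x)$. There is $\beta>0$ such that, for $d(x,y)\le1$,
\[\angle_x(S_t^\pm(x),S^\pm(x))\lesssim e^{-\tau t},\qquad\angle_x(S^\pm(x),S^\pm(y))\lesssim d(x,y)^\beta.\]
\end{claim}

\begin{proof}
We treat $S^+$; for $S^-$ replace $a$ by $a^{-1}$. Let $\epsilon=\tau/4$. By Claim~\ref{exponents} and \eqref{cusp}, there is a gauge $M$ such that $\|\kappa(x,xa^t)-t\lambda\|$ and $Cr(xa^t)$ are at most $\epsilon t+\log M(x)$ for all $t\ge0$. Suppose that $d(x,y)\le1$ and $d(xa^t,ya^t)\le1$. Let $t'\in\{t,t+1\}$ and $v\in S^+_{t'}(y)$. The singular value decomposition and \eqref{basic} give
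\begin{align*}
\dist_x(v,S_t^+(x))&\lesssim e^{-(\lambda_i-\epsilon)t}\|v\|_{xa^t}\lesssim e^{-(\lambda_i-3\epsilon)t}\|v\|_{ya^{t'}}\\
&\lesssim e^{-(\lambda_i-\lambda_{i+1}-4\epsilon)t}\|v\|_y\lesssim e^{-\tau t}\|v\|_x.
\end{align*}
Taking $y=x$ and $t'=t+1$ proves convergence and the first estimate. For the second, choose $c>0$ such that right translation by $a$ is $e^c$-Lipschitz. Take $t'=t=\lfloor-c^{-1}\log d(x,y)\rfloor$, and combine the display with the first estimate at $x$ and at $y$. This gives the claim with $\beta=\tau/c$.
\end{proof}

\begin{claim}\label{transverse}
Almost everywhere $V=S^+(x)\oplus S^-(x)$. The projection $\Pi_i(x)$ onto $S^+(x)$ along $S^-(x)$ is tame.
\end{claim}

\begin{proof}
Let $\vartheta_t(x)=\|w_t^-\wedge w_t^+\|_x$, where $w_t^\pm$ is a unit vector in the top exterior power of $S_t^\pm(x)$. Define $\vartheta(x)$ in the same way from $S^\pm(x)$. By Claim~\ref{holder}, $|\vartheta_t(x)-\vartheta(x)|\lesssim e^{-\tau t}$. Consider the identity maps
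\[\textstyle(\bigwedge^iV,\|\cdot\|_{xa^{-t}})\xrightarrow{\ J^-\ }(\bigwedge^iV,\|\cdot\|_x)\xrightarrow{\ J^+\ }(\bigwedge^iV,\|\cdot\|_{xa^t}).\]
The second singular value of $J^\pm/\|J^\pm\|$ is $\lesssim e^{-\tau t}$. So, up to an error of this size, $J^\pm/\|J^\pm\|$ equals its top singular part $J_0^\pm$, which has rank one and norm one. The image of $J_0^-$ is spanned by $w_t^-$, and $J_0^+w$ has norm $\|w\wedge w_t^+\|_x$. Thus $\|J_0^+J_0^-\|=\vartheta_t(x)$, and for some gauge $M$,
\[\vartheta(x)\ge\frac{\|J^+J^-\|}{\|J^+\|\,\|J^-\|}-M(x)e^{-\tau t}.\]
By Claim~\ref{exponents}, the quotient is $e^{o(t)}$ for $t\in\Sigma$, uniformly on almost every orbit. Choosing one large $t\in\Sigma$ for the whole orbit gives $\inf_\gamma\vartheta(\gamma x)>0$. Hence the two spaces are complementary, and $\|\Pi_i(x)\|_x\le1/\vartheta(x)\lesssim1$. The H\"older estimate follows from Claim~\ref{holder} and the identity
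\[\Pi_i(x)-\Pi_i(y)=\Pi_i(x)(1-\Pi_i(y))-(1-\Pi_i(x))\Pi_i(y).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{oseledets}]
We use the deterministic multiplicative ergodic theorem \cite[Proposition 1.3]{Ruelle}. It concerns products $P_t=T_t\cdots T_1$ of matrices with $\log\|T_t\|=o(t)$, for which $\kappa(P_t)/t$ converges. It states that $(P_t^*P_t)^{1/2t}$ converges, and that an eigenvector of the limit with eigenvalue $e^\nu$ grows under $P_t$ at exponential rate $\nu$. By \eqref{cusp}, \eqref{basic} and Claim~\ref{exponents}, this applies to $P_t=f(xa^{\pm t})^{-1}f(x)$ for almost every $x$. Write $S^{\pm}_{(i)}$ for the spaces $S^\pm(x)$ attached to the index $i$. We obtain, as $t\to+\infty$,
\[\|v\|_{xa^t}\le e^{\lambda_{i+1}t+o(t)}\ \ (v\in S^+_{(i)}),\qquad\|v\|_{xa^{-t}}\le e^{-\lambda_it+o(t)}\ \ (v\in S^-_{(i)}).\]
These bounds also hold for $S^+_{(0)}\coloneqq V$ and $S^-_{(n)}\coloneqq V$.

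If a value $\nu$ occupies exactly the positions $i+1,\dots,i'$ of $\lambda$, set $E_\nu=S^+_{(i)}\cap S^-_{(i')}$. The spaces $S^+_{(i)}$ decrease with $i$ and the spaces $S^-_{(i)}$ increase. So Claim~\ref{transverse} gives $V=\bigoplus E_\nu$ and $\dim E_\nu=i'-i$. Let $\Phi_X(x)$ act on $E_\nu$ as $-\nu$. Then
\[\Phi_X=-\lambda_1+\sum_{\lambda_i>\lambda_{i+1}}(\lambda_i-\lambda_{i+1})\Pi_i\]
is tame. The operator $f(xa^t)^{-1}e^{t\Phi_X(x)}$ has norm at most $e^{o(|t|)}$. Its determinant has absolute value $e^{o(|t|)}$ by Claim~\ref{exponents}. This proves \eqref{track}.

Condition \eqref{track} determines $\Phi_X(x)$: its eigenspace for $-\nu$ consists of the vectors with $\|v\|_{xa^t}\le e^{\nu t+o(|t|)}$ as $t\to\pm\infty$. If $\Ad(g)X=\pm X$, then $xga^t=xa^{\pm t}g$. By \eqref{cusp} and \eqref{basic}, the norms at this point and at $xa^{\pm t}$ agree up to a factor $e^{o(|t|)}$. This gives the last statement.
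\end{proof}

\subsection{The translation action on $\cT$}

Margulis proves superrigidity by showing that certain equivariant maps have finite-dimensional span under $L$; see \cite[Chapter VII]{Margulis} and \cite[Chapter 16]{Morris}. In that setting, linear relations among $a$-invariant maps descend to $\Gamma\backslash L$, where they are constant by ergodicity. Relations among tame maps do not descend. We propagate them along horospherical subgroups instead, as in the Hopf argument.

\begin{lemma}\label{key}
Let $X$ be full, $a=\exp X$, $\zeta\in\CC^\times$ and $\mu=\log|\zeta|$. Let $s_1,\dots,s_m\in\cT\otimes\CC$ be linearly independent, with $R_as_j=\zeta s_j$. Then for almost every $x$, the values $s_1(x),\dots,s_m(x)$ are linearly independent and lie in the $\mu$-eigenspace of $\ad\Phi_X(x)$. In particular, $m\le n^2$.
\end{lemma}

\begin{proof}
Choose $M$ and $\beta$ witnessing tameness of all the $s_j$. Let $u$ belong to the contracting horospherical subgroup, so that $d(xua^t,xa^t)=d(a^{-t}ua^t,1)$ decays exponentially as $t\to+\infty$. On $\Gamma\backslash L$, the functions $x\mapsto M(xa^t)$ and $x\mapsto M(xua^t)$ all have the same distribution as $M$. By Fatou's lemma, for almost every $x$ they are both bounded along some sequence $t\to+\infty$, and along some sequence $t\to-\infty$.

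Fix a generic $x$. For $b\in\End(V)\otimes\CC$, let $b=\sum b_\nu$ be the decomposition into eigenvectors of $\ad\Phi_X(x)$. By \eqref{track},
\begin{equation}\label{growth}
\|b\|_{xa^t}=e^{o(|t|)}\max_\nu e^{-\nu t}\|b_\nu\|.
\end{equation}
Let $s$ be one of the $s_j$. Since $s(xa^t)=\zeta^ts(x)$, we have $\|s(x)\|_{xa^t}\le e^{-\mu t}M(xa^t)$. Comparing with \eqref{growth} along the two sequences shows that $s(x)=s(x)_\mu$. Next, for large positive $t$,
\begin{align*}
\|s(xu)-s(x)\|_{xa^t}&=e^{-\mu t}\|s(xua^t)-s(xa^t)\|_{xa^t}\\
&\le e^{-\mu t}M(xa^t)M(xua^t)\,d(xua^t,xa^t)^\beta.
\end{align*}
The last factor decays exponentially. So by \eqref{growth}, the $\mu$-component of $s(xu)-s(x)$ vanishes, that is, $s(x)=s(xu)_\mu$.

Let $\mathcal R(x)\subset\CC^m$ be the space of linear relations among the $s_j(x)$. We have shown that $\mathcal R(xu)\subset\mathcal R(x)$ almost everywhere. Using $u^{-1}$ gives equality. Letting $t\to-\infty$ gives the same for the expanding horospherical subgroup. These two subgroups generate $L$. So $\mathcal R$ is almost everywhere invariant under each right translation, and is essentially constant by Fubini's theorem. As the $s_j$ are linearly independent, the constant is $\{0\}$.
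\end{proof}

Let $\cB\subset\cT$ be the subalgebra of elements whose $L$-translates span a finite-dimensional space. Right translation is continuous for local convergence in measure, so $L$ acts continuously on each such span. For $s\in\cB$, write $R_gs=\sum c_j(g)s_j$ with $c_j$ continuous. By Fubini's theorem, there is $x_0$ with $s(x_0g)=\sum c_j(g)s_j(x_0)$ for almost every $g$. So the elements of $\cB$ have continuous representatives, which we use from now on.

\begin{lemma}\label{finite}
The algebra $\cB$ is finite-dimensional. For every full $X$, we have $\Phi_X\in\cB$, and the derivative $dR(X)$ acts on $\cB$ as $\ad\Phi_X$.
\end{lemma}

\begin{proof}
Let $W\subset\cT$ be finite-dimensional and $A$-invariant, and let $a'$ be the exponential of a full element. Let $P$ be the characteristic polynomial of $R_{a'}$ on $W$. The kernel of $P(R_{a'})$ in $\cT$ contains $W$ and is invariant under the centraliser $Z_L(a')$. It is finite-dimensional, by Lemma~\ref{key} applied to each linear factor of $P$. So the span of the $Z_L(a')$-translates of $W$ is finite-dimensional. It is again $A$-invariant, because $A\subset Z_L(a')$.

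Since every simple factor has rank at least two, the kernel of each restricted root contains a full element. So each root subgroup, as well as $Z_L(A)$, lies in a centraliser of the above form. The big Bruhat cell is a finite product of such subgroups. Being open and dense, its square is $L$. Hence $L$ is a finite product of these centralisers, and iterating the first paragraph gives $W\subset\cB$. This applies to $W=\RR\Phi_X$, which is $A$-invariant by Proposition~\ref{oseledets}.

Now let $W\subset\cB$ be finite-dimensional and $L$-invariant. Then $dR(X)$ is diagonalisable on $W$ with real eigenvalues. By Lemma~\ref{key}, evaluation at almost every $x$ embeds its $\mu$-eigenspace in the $\mu$-eigenspace of $\ad\Phi_X(x)$. So $dR(X)=\ad\Phi_X$ on $W$, and $\dim W\le n^2$. As $\cB$ is a directed union of such spaces, the lemma follows.
\end{proof}

\begin{prop}\label{rho}
There is a continuous representation $\rho\colon L\to\GL(V)$ such that
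\[\Theta(Y)\colon x\mapsto\rho(x)\,d\rho(Y)\,\rho(x)^{-1}\]
is tame for every $Y\in\fl$. Moreover, $\Theta(X)=\Phi_X$ for all $X$ in a set of full elements that spans $\fa$.
\end{prop}

\begin{proof}
The elements $Y\in\fl$ for which $dR(Y)$ is an inner derivation of $\cB$ form an ideal. By Lemma~\ref{finite} it contains a full element, so it equals $\fl$. Thus the finite-dimensional Lie algebra $\{(Y,b)\in\fl\times\cB:dR(Y)=\ad b\}$ surjects onto $\fl$. By Levi's theorem this surjection splits. We obtain a Lie algebra homomorphism $\Theta\colon\fl\to\cB$ with $\ad\Theta(Y)=dR(Y)$.

Then $dR(Y)\Theta(Y')=\Theta([Y,Y'])$, so $R_g\Theta(Y)=\Theta(\Ad(g)Y)$ for $g\in L$. Let $\rho$ integrate the representation $Y\mapsto\Theta(Y)(1)$. Evaluating the last identity at $1$ gives the stated formula for $\Theta$.

Let $X$ be a sum of coroots of restricted roots, one from each simple factor. Such elements are full and span $\fa$. The product of the corresponding reflections is represented by some $w\in L$ with $\Ad(w)X=-X$. By Lemma~\ref{finite}, the element $z=\Phi_X-\Theta(X)$ is central in $\cB$. It is therefore killed by $dR(\fl)$, and $R_wz=z$. On the other hand, $R_wz=-z$ by Proposition~\ref{oseledets}. So $z=0$.
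\end{proof}

\subsection{Endgame}

Let $Z<\GL(V)$ be the centraliser of $\rho(L)$. The next step is modelled on the use of orbit maps in \cite[Section 5.3]{DFHM}.

\begin{claim}\label{factor}
There is a map $\psi\colon\Gamma\to Z$ such that $f$ is close to $\gamma\mapsto\rho(\gamma)\psi(\gamma)$.
\end{claim}

\begin{proof}
Let $M$ be a gauge witnessing tameness of $\Theta(Y)$ for $Y$ in a basis of $\fl$. Choose $x_0$ with $M(x_0)<\infty$ and $p(x_0)=1$. Put $h(\gamma)=\rho(\gamma)^{-1}f(\gamma)$. Then
\[\|h(\gamma)^{-1}\,d\rho(\Ad(x_0)Y)\,h(\gamma)\|=\|\Theta(Y)(\gamma x_0)\|_{\gamma x_0}\le M(x_0).\]
So the representations $h(\gamma)^{-1}d\rho\,h(\gamma)$ of $\fl$ form a bounded subset of the conjugacy class of $d\rho$. This class is closed: finite-dimensional representations of $\fl$ are completely reducible, hence determined by their traces on the enveloping algebra. By Baire's theorem, the orbit map identifies the class homeomorphically with $Z\backslash\GL(V)$. Hence $h(\Gamma)\subset ZK$ for a compact set $K$.
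\end{proof}

We replace $f$ by $\rho\psi$. We also change the inner product on $V$ to one compatible with the Cartan involution of $L$. Then $\rho(K_L)$ is orthogonal, $d\rho(\fa)$ is symmetric, and $d\rho(\fl)$ and $Z$ are stable under adjoints. Both changes preserve \eqref{track}, and they preserve \eqref{hyp} after adding a constant to $\omega$. Now
\begin{equation}\label{split}
f(\delta)^{-1}f(\delta\gamma)=\rho(\gamma)\cdot\psi(\delta)^{-1}\psi(\delta\gamma).
\end{equation}

The weight spaces of $\fa$ in $V$ are orthogonal and $Z$-invariant. List the weights with multiplicity as $\chi_1,\dots,\chi_n$. For $z\in Z$, let $\eta_1(z),\dots,\eta_n(z)$ be the corresponding list of logarithmic singular values of $z$ on the weight spaces, decreasing within each weight space. Since $z$ commutes with $\rho(K_L)$, for $g\in L$ the vector $\kappa(\rho(g)z)$ is a rearrangement of
\begin{equation}\label{list}
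\big(\chi_i(\kappa_L(g))+\eta_i(z)\big)_{1\le i\le n}.
\end{equation}
For $X\in\fa$ we have $\sum_i\chi_i(X)\eta_i(z)=\frac12\operatorname{tr}(d\rho(X)\log z^*z)$. This vanishes, because $\log z^*z$ commutes with $d\rho(\fl)$ and $\fl=[\fl,\fl]$. Hence
\begin{equation}\label{pythagoras}
\|\kappa(\rho(g)z)\|^2=\|\kappa(\rho(g))\|^2+\|\kappa(z)\|^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{sublinear}]
It remains to show that $\psi$ has zero drift. By \eqref{split} and \eqref{pythagoras}, $\ell_\psi\le\ell_f$ is finite. Let $X$ be in the spanning set of Proposition~\ref{rho}, and put $a=\exp X$ and $\gamma_t=\alpha(x,a^t)$. For almost every $x$ we have $e^{t\Phi_X(x)}=\rho(xa^tx^{-1})$, so \eqref{track}, \eqref{lip} and \eqref{cusp} give
\[\kappa(f(x)^{-1}f(xa^t))=\kappa(\rho(a^t))+o(t)=\kappa(\rho(\gamma_t))+o(t).\]
Since $|\gamma_t|=O(t)$, it follows from \eqref{hyp} that $\kappa(f(\delta)^{-1}f(\delta\gamma_t))=\kappa(\rho(\gamma_t))+o(t)$ uniformly in $\delta\in\Gamma$. Both sides are $O(t)$. So \eqref{split} and \eqref{pythagoras} give $\ell_\psi(\gamma_t)^2=o(t^2)$, and Lemma~\ref{spanning} applies.
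\end{proof}

The list \eqref{list} is only known up to order, so we cannot yet read off the singular values of $\psi$ from those of $f$. We separate the weights by a perturbation that moves $\rho$ linearly and $\psi$ sublinearly.

\begin{claim}\label{separate}
If $\omega$ is bounded, then $\psi$ is a geometric quasihomomorphism to $\GL(V)$.
\end{claim}

\begin{proof}
Choose $X_0\in\fa^+$ on which any two distinct weights differ by at least $1$. Let $h_t=\alpha(x,\exp tX_0)$ for a generic $x$. By \eqref{cusp} and Lemma~\ref{spanning},
\[\kappa_L(h_t)=tX_0+o(t),\qquad\ell_\psi(h_t)=o(t).\]
Let $\gamma,\delta,\delta'\in\Gamma$, and put $z=\psi(\delta)^{-1}\psi(\delta\gamma)$ and $z'=\psi(\delta')^{-1}\psi(\delta'\gamma)$. Let $T\in\NN$ and $1\le j\le n!+1$. Lemma~\ref{ams} gives $\sigma_j\in E$ such that $\gamma_j=\gamma\sigma_jh_{jT}$ satisfies
\[\kappa_L(\gamma_j)=\kappa_L(\gamma)+jTX_0+o(T),\qquad\ell_\psi(\gamma^{-1}\gamma_j)=o(T),\]
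uniformly in $\gamma$. By the second estimate and \eqref{lip}, replacing $\gamma$ by $\gamma_j$ in the definitions of $z$ and $z'$ changes each $\eta_i$ by $o(T)$.

The vectors $\kappa(f(\delta)^{-1}f(\delta\gamma_j))$ and $\kappa(f(\delta')^{-1}f(\delta'\gamma_j))$ differ by at most $2\sup\omega$. So by \eqref{split} and \eqref{list}, for each $j$ there is a permutation $\pi$ such that
\begin{equation}\label{perm}
\big|(\chi_i-\chi_{\pi(i)})(\kappa_L(\gamma)+jTX_0)+\eta_i(z)-\eta_{\pi(i)}(z')\big|\le\epsilon(T)\qquad\text{for all }i.
\end{equation}
Here $\epsilon(T)=o(T)$ does not depend on $\gamma,\delta,\delta'$ or $j$. Fix once and for all $T$ with $2\epsilon(T)<T$.

Two different values of $j$ share the same permutation $\pi$. Subtracting the two instances of \eqref{perm} gives $|(\chi_i-\chi_{\pi(i)})(X_0)|<1$, so $\chi_i=\chi_{\pi(i)}$ for all $i$. Then \eqref{perm} reads $|\eta_i(z)-\eta_{\pi(i)}(z')|\le\epsilon(T)$. Hence $\|\kappa(z)-\kappa(z')\|\le\sqrt n\,\epsilon(T)$. Take $\delta'=1$ and apply Lemma~\ref{cartan}.
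\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $G=\GL(V)$. By Lemma~\ref{cartan}, $f$ satisfies \eqref{hyp} with $\omega$ bounded. So $f$ is close to $\rho\psi$, where $\psi$ has zero drift and is geometric by Claim~\ref{separate}. By Proposition~\ref{zero drift}, $\psi$ is bounded. Thus $f(\gamma)=\rho(\gamma)k(\gamma)$ with $k$ bounded.

In general, embed $G$ as an algebraic subgroup of some $\GL(V)$, and take $\rho$ and $k$ as above. By Chevalley's theorem, $G$ is the stabiliser of a line $\RR v$ in an algebraic representation of $\GL(V)$. Let $\chi\colon G\to\GL_1(\RR)$ be the character on this line. Then $\chi\circ f$ is a geometric quasihomomorphism. Since $L$ has no non-trivial characters, $\chi\circ f$ is bounded by the first case. So the vectors $\rho(\gamma)^{-1}v=k(\gamma)f(\gamma)^{-1}v$ are bounded. By Lemma~\ref{borel}, $\rho(L)$ fixes $v$, and hence lies in $G$. It follows that $k(\Gamma)$ is a bounded subset of $G$.

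For uniqueness, suppose that $\rho$ and $\rho'$ are close on $\Gamma$. Then the identity has bounded $\Gamma$-orbit in the representation $g\cdot b=\rho(g)b\rho'(g)^{-1}$ on $\End(V)$. By Lemma~\ref{borel} it is fixed by $L$, so $\rho=\rho'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{symmetric}]
Let $o$ be a base point, and choose $f\colon\Gamma\to G$ with $f(\gamma)o=u(\gamma)$. By hypothesis, the Cartan projections of $f(\delta)^{-1}f(\delta\gamma)$ and $f(1)^{-1}f(\gamma)$ are uniformly close. So $f$ is a geometric quasihomomorphism by Lemma~\ref{cartan}, and Theorem~\ref{main} applies.
\end{proof}

\section{Counterexamples in rank one}\label{s:cex}

We use the following result \cite[Theorem 1.1]{BS}. Let $Y$ be a geodesic Gromov hyperbolic space with bounded growth at some scale, such as a Cayley graph of a hyperbolic group or a rank-one symmetric space. Then there are $m\geq2$, $\lambda>0$ and a map $\iota\colon Y\to\HH^m$ with
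\begin{equation}\label{similar}
d(\iota y,\iota y')=\lambda\,d(y,y')+O(1).
\end{equation}
Such a map induces an embedding $\partial\iota\colon\partial Y\to\partial\HH^m$. We work in the hyperboloid model $x_0^2-x_1^2-\dots-x_m^2=1$, $x_0>0$, where boundary points are isotropic rays.

\begin{proof}[Proof of Theorem~\ref{rankone}]
Let $Y$ be a Cayley graph of $\Gamma$, or the symmetric space of the rank-one factor. Then $\Gamma$ acts on $Y$ with two independent loxodromic elements; in the second case this follows from Zariski-density. The limit set $\Omega\subset\partial Y$ is perfect, and attracting points of loxodromic elements are dense in it. Finite-index subgroups have the same limit set.

We first bend $\iota$ along a hyperplane. Choose coordinates so that $\partial\iota(\Omega)$ meets both $\{x_1>0\}$ and $\{x_1<0\}$. Define $b\colon\HH^m\to\HH^{m+1}$ by
\[b(x_0,\dots,x_m)=\big(x_0,\max(x_1,0),x_2,\dots,x_m,\max(-x_1,0)\big).\]
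This is isometric on each side of $\{x_1=0\}$. If $x_1>0>x_1'$, then
\[\cosh d(bx,bx')=x_0x_0'-\sum_{i\ge2}x_ix_i'\ge|x_1x_1'|,\qquad\cosh d(x,x')=\cosh d(bx,bx')+|x_1x_1'|.\]
So $b$ changes distances by a bounded amount, and $\jmath=b\circ\iota$ still satisfies \eqref{similar}. For $U\subset\Omega$, let $\langle U\rangle\subset\RR^{m+2}$ be the linear span of $\partial\jmath(U)$. Let $U$ be the non-empty open subset of $\Omega$ that $\partial\iota$ sends into $\{x_1>0\}$. The last coordinate vanishes on $\langle U\rangle$ but not on $\langle\Omega\rangle$, so $\dim\langle U\rangle<\dim\langle\Omega\rangle$.

Fix $y_0\in Y$ and $o\in\HH^{m+1}$, and choose $f(\gamma)\in\SO(m+1,1)^\circ$ with $f(\gamma)o=\jmath(\gamma y_0)$. In rank one the Cartan projection is given by the distance. So $f$ is a geometric quasihomomorphism, by \eqref{similar} and Lemma~\ref{cartan}.

Suppose that $f$ is close to an Ulam quasihomomorphism $f'$ on a finite-index subgroup $\Gamma'$. We let $\SO(m+1,1)$ act on $\HH^{m+1}$ projectively. For $\gamma,\delta\in\Gamma'$, the points $f'(\gamma)\jmath(\delta y_0)$ and $\jmath(\gamma\delta y_0)$ are at uniformly bounded distance. Letting $\delta y_0$ tend to the boundary gives
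\[f'(\gamma)\,\partial\jmath(\xi)=\partial\jmath(\gamma\xi)\qquad\text{for all }\xi\in\Omega.\]
Choose a loxodromic $\gamma\in\Gamma'$ with attracting point in $U$. As $\Omega$ is perfect, there is a finite set $F\subset\Omega$ that avoids the repelling point and satisfies $\langle F\rangle=\langle\Omega\rangle$. For large $k$ we have $\gamma^kF\subset U$. So the invertible matrix $f'(\gamma^k)$ maps $\langle\Omega\rangle$ into $\langle U\rangle$, which is impossible.
\end{proof}

\end{document}
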